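# Sharp Strichartz Inequalities for the Kinetic Transport Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best constant and all non-negative extremal functions are determined for the Strichartz estimates of the kinetic transport equation, in every dimension and for every admissible exponent. The proof turns time into a rotation angle. It rests on a sharp inequality on the projective line, obtained by averaging Ptolemy's identity over rotations. As applications, we derive a family of sharp estimates for the harmonic oscillator and an explicit lower bound for the constant in the Strichartz inequality for orthonormal functions.

## 1. Introduction

A cloud of freely moving particles spreads out, so its spatial density is more integrable than conservation of mass alone would predict. This effect is quantified by the Strichartz estimates for the kinetic transport equation, discovered by Castella and Perthame [6] and studied further by Keel and Tao [17]. Their range of validity was completed when the endpoint estimate was disproved, by Guo and Peng [14] in dimension one and by Bennett, Bez, Gutiérrez, and Lee [3] in higher dimensions. They are also the classical limit of the Strichartz inequality for orthonormal functions of Frank, Lewin, Lieb, and Seiringer [12] (see [13, 19]).

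Much less is known about their sharp form. In each dimension there is one exponent for which the time and space norms agree. There the estimate is dual to the endpoint inequality for the X-ray transform (cf. [4]). Its best constant, conjectured by Baernstein and Loss [1], was found by Christ [7] and Drouot [9], and its extremal functions were classified in [7] and by Flock [11]. In dimension one, a second exponent is covered by the affine Hardy–Littlewood–Sobolev inequality of Haddad and Ludwig [16]. As far as we know, the sharp form has remained open for all other exponents. The proofs in [7, 9, 11] use rearrangements together with a projective symmetry of space-time, which is lost when the two norms differ.

Our approach has a parallel in convex geometry. Haberl and Schuster [15] wrote a large class of Euclidean functionals as rotation averages of a single affine one. They then used Jensen's inequality to move the average outside, where the invariance of Haar measure removes the rotations. No sharpness is lost, since the extremal bodies are rotation invariant.

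In this article we settle the problem for all exponents. After compactifying time to a circle, we apply Jensen's inequality to a rotation average twice on each particle trajectory. The first application separates a product of two chord kernels, and the second turns Ptolemy's identity into a recursion for mean chord lengths. In both steps the quantities being averaged are $\mathrm{SL}(2)$ invariant. This is essential, because no single Euclidean structure fits all trajectories.

Finally, we show that the sharp Strichartz inequality is the strongest member of a family of rotation invariant estimates for the harmonic oscillator, and we compute the semiclassical lower bound for the constant in the inequality of [12, 13].

## 2. Statement of principal results

Let $d\ge1$. We identify a point $(x,v)\in\mathbb R^d\times\mathbb R^d$ with the $d\times2$ matrix $Z$ having columns $x$ and $v$. The solution of $\partial_tF+v\cdot\nabla_xF=0$ with initial value $f$ has the spatial density
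$$\rho f(t,x)=\int_{\mathbb R^d}f(x-tv,v)\,dv .$$
A prime on an exponent denotes its conjugate. Throughout, we assume that
$$1<p<\frac{d+1}{d-1},\qquad q=\frac{2p'}{d},\qquad a=\frac{2p}{p+1},\tag{2.1}$$
where the upper bound is $\infty$ if $d=1$. Apart from the trivial case $p=1$, these are precisely the exponents for which $\rho$ maps $L^a(\mathbb R^{2d})$ to $L^q_tL^p_x$ (see [3]). Put
$$C_{d,p}=\left(\pi^d\,\frac{\Gamma(p')\,\Gamma\big(p'-\frac{d+1}2\big)}{\Gamma\big(p'-\frac12\big)\,\Gamma\big(p'-\frac d2\big)}\right)^{1/(2p')}$$
and
$$f_p(Z)=\det(I+Z^{\mathrm T}Z)^{-\frac{p+1}{2(p-1)}}=\big((1+|x|^2)(1+|v|^2)-(x\cdot v)^2\big)^{-\frac{p+1}{2(p-1)}}.$$

**Theorem 1.** *If $f\in L^a(\mathbb R^{2d})$ is non-negative, then*
$$\|\rho f\|_{L^q_tL^p_x}\le C_{d,p}\,\|f\|_a .$$
*Equality holds if and only if $f(Z)=c\,f_p\big(B(Z-Z_0)M\big)$ a.e., for some $c\ge0$, $Z_0\in\mathbb R^{d\times2}$, $B\in\mathrm{GL}(d)$, and $M\in\mathrm{GL}(2)$.*

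Since $|\rho f|\le\rho|f|$, the inequality extends to complex valued $f$. Applying it to $|f|^r$ gives the sharp estimates with an additional $L^r$ norm in the velocity variable.

**Examples:**

(a) If $p=q=\frac{d+2}d$, then $C_{d,p}^{\,d+2}=\pi^{d+1/2}\,\Gamma(\frac{d+2}2)/\Gamma(\frac{d+1}2)$. This is the constant of [7, 9] in the present coordinates.

(b) If $d=1$ and $p=2$, then $C_{1,2}^{\,4}=4$, and Theorem 1 is a planar case of the inequality of [16].

(c) As $p\to1$, we have $C_{d,p}\to1$. At the other end of the range, $C_{d,p}^{\,2p'}$ has a simple pole at $p'=\frac{d+1}2$. This gives the exact rate at which the endpoint estimate fails.

We deduce Theorem 1 from its dual form, which is a sharp mixed norm inequality for the X-ray transform
$$\rho^*g(x,v)=\int_{\mathbb R}g(t,x+tv)\,dt .$$

**Theorem 2.** *If $g\in L^{q'}_tL^{p'}_x$ is non-negative and not $0$ a.e., then*
$$\|\rho^*g\|_{a'}\le C_{d,p}\,\|g\|_{L^{q'}_tL^{p'}_x}.$$
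*Equality holds if and only if*
$$g(t,x)=\big(Q(1,t)+|B(x-x_0-tv_0)|^2\big)^{-1}\quad\text{a.e.},\tag{2.2}$$
*where $Q$ is a positive definite quadratic form on $\mathbb R^2$, $B\in\mathrm{GL}(d)$, and $x_0,v_0\in\mathbb R^d$.*

Behind both results lies an inequality on the projective line $\mathbb T=\mathbb R/\pi\mathbb Z$. We write $\langle\cdot\rangle$ and $\langle\!\langle\cdot\rangle\!\rangle$ for mean values over $\mathbb T$ and $\mathbb T^2$, and we put $e_\theta=(\cos\theta,\sin\theta)$ and
$$\kappa_r=\langle|\sin|^r\rangle=\frac{\Gamma(\frac{r+1}2)}{\sqrt\pi\,\Gamma(\frac r2+1)},\qquad r>-1 .$$

**Definition.** *A function on $\mathbb T$ is called elliptic if it coincides a.e. with $\theta\mapsto1/Q(e_\theta)$ for a positive definite quadratic form $Q$ on $\mathbb R^2$.*

**Theorem 3.** *Let $\alpha\ge0$, $\beta>0$, and $m=\alpha+\beta$. Let $\phi,w\ge0$ be Borel functions on $\mathbb T$ such that $\langle w\rangle=1$ and $\phi$ vanishes wherever $w$ does. If $V(\theta)=\int_0^\theta w$, then*
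$$\Big\langle\!\!\Big\langle\big(\phi(\theta)\phi(\eta)\big)^{1+\frac m2}\,|\sin(\theta-\eta)|^\beta\left(\frac{|\sin(V(\theta)-V(\eta))|}{\sqrt{w(\theta)w(\eta)}}\right)^{\!\alpha}\Big\rangle\!\!\Big\rangle\ \ge\ \kappa_m\langle\phi\rangle^{m+2},\tag{2.3}$$
*where the integrand is $0$ if $\phi(\theta)\phi(\eta)=0$. For $0<\langle\phi\rangle<\infty$, equality holds if and only if $\phi$ is elliptic and, in case $\alpha>0$, also $w$ is elliptic.*

For $\alpha=0$, this is the reverse Hardy–Littlewood–Sobolev inequality in dimension one of Dou and Zhu [8] and Beckner [2], a relative of Busemann's random simplex inequality [5]. The additional feature is the arbitrary weight $w$. In our application it is determined by the function $t\mapsto\|g(t,\cdot)\|_{p'}$, and it allows us to reach the range $p<\frac{d+2}d$.

## 3. Background material

In this section we collect what we need about maps of the projective line and about the compactification of time.

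A *lift* is a non-decreasing, right-continuous function $\Theta:\mathbb R\to\mathbb R$ with $\Theta(u+\pi)=\Theta(u)+\pi$. Its derivative $\Theta'$ exists a.e. and satisfies $\int_u^{u+\xi}\Theta'\le\Theta(u+\xi)-\Theta(u)$ for $\xi>0$. We call a continuous lift *projective* if $e_{\Theta(u)}=Le_u/|Le_u|$ for some $L\in\mathrm{SL}(2)$. In this case $\Theta'(u)=|Le_u|^{-2}$ and
$$\sin\big(\Theta(u+\xi)-\Theta(u)\big)=\sqrt{\Theta'(u)\Theta'(u+\xi)}\,\sin\xi .\tag{3.1}$$
The projective lifts form a group. They are exactly the primitives of the elliptic functions with mean value $1$. We also note that
$$\int_{\mathbb R}\frac{dt}{Q(1,t)}=\frac{\pi}{\sqrt{\det Q}}\tag{3.2}$$
if $Q$ is positive definite, and that this integral diverges if $Q$ is positive semidefinite and singular.

For $\theta_1,\dots,\theta_4\in\mathbb R$ and $S_{ij}=\sin(\theta_j-\theta_i)$, *Ptolemy's identity* reads
$$S_{12}S_{34}+S_{14}S_{23}=S_{13}S_{24}.\tag{3.3}$$
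The quotient $S_{12}S_{34}/(S_{13}S_{24})$ is a cross ratio of the four corresponding points of $\mathbb T$.

The only deep result we use is the sharp Hardy–Littlewood–Sobolev inequality on the line. We state it after the substitution $t=\tan\theta$.

**Theorem 3.1** (Lieb [18]). *If $0<\lambda<1$ and $A\ge0$ is measurable on $\mathbb T$, then*
$$\big\langle\!\big\langle A(\theta)A(\eta)\,|\sin(\theta-\eta)|^{-\lambda}\big\rangle\!\big\rangle\le\kappa_{-\lambda}\big\langle A^{2/(2-\lambda)}\big\rangle^{2-\lambda},$$
*with equality if $A^{2/(2-\lambda)}$ is elliptic.*

From now on, outside of Theorem 3 and its proof, we put $m=2/(p-1)$. Then (2.1) says that $m>d-1$ and
$$p'=\frac{m+2}2,\qquad a'=m+2,\qquad q'=\frac{m+2}{m+2-d}.$$
Moreover,
$$C_{d,p}^{\,m+2}=\pi^d\,\frac{\kappa_{m-d}}{\kappa_m}.\tag{3.4}$$

Next we recall the classical lens transform (cf. [21]). For a Borel function $g\ge0$ on $\mathbb R\times\mathbb R^d$ and $|\theta|<\pi/2$, let
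$$h(\theta,y)=\frac1{\cos^2\theta}\,g\Big(\tan\theta,\frac y{\cos\theta}\Big),\qquad A(\theta)=\int_{\mathbb R^d}h(\theta,y)^{p'}dy,\qquad\phi_Z(\theta)=h(\theta,Ze_\theta).$$
We regard $A$ and $\phi_Z$ as functions on $\mathbb T$. With $t=\tan\theta$, we have $\phi_Z(\theta)=(1+t^2)\,g(t,x+tv)$ and, since $d/p'=2/q$, also $A(\theta)^{q'/p'}=(1+t^2)\|g(t,\cdot)\|_{p'}^{q'}$. Hence
$$\rho^*g(Z)=\pi\langle\phi_Z\rangle,\qquad\|g\|^{q'}_{L^{q'}_tL^{p'}_x}=\pi\big\langle A^{2/(m+2-d)}\big\rangle .\tag{3.5}$$
For $\theta\ne\eta$ in $\mathbb T$, the linear map $Z\mapsto(Ze_\theta,Ze_\eta)$ has Jacobian $|\sin(\theta-\eta)|^d$. Therefore,
$$\int_{\mathbb R^{2d}}\big(\phi_Z(\theta)\phi_Z(\eta)\big)^{p'}dZ=\frac{A(\theta)A(\eta)}{|\sin(\theta-\eta)|^{d}}.\tag{3.6}$$
Parametrizing a line by two of its points in this way goes back to Blaschke and Petkantschin. It was used for the X-ray transform by Drury [10].

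## 4. Auxiliary results

We first prove the inequality for chords on which Theorem 3 is based. It is the geometric mean version of an inequality for centro-affine curves proposed by Tabachnikov [20]. The proof is elementary, and we make no claim that taking geometric means in Ptolemy's identity is new.

**Lemma 4.1.** *Let $\Theta$ be a lift such that $\log\Theta'$ is integrable on $\mathbb T$, and put*
$$s_\Theta(\xi)=\exp\big\langle\log\sin\big(\Theta(\cdot+\xi)-\Theta\big)\big\rangle,\qquad J_\Theta=\exp\langle\log\Theta'\rangle .$$
*Then*
$$s_\Theta(\xi)\ge J_\Theta\sin\xi,\qquad0<\xi<\pi .\tag{4.1}$$
*Equality holds for a.e. $\xi$ if and only if $\Theta$ is projective.*

*Proof.* Write $s=s_\Theta$ and $\Delta_\xi(u)=\Theta(u+\xi)-\Theta(u)$. By Jensen's inequality,
$$\log\Delta_\xi(u)\ge\log\xi+\frac1\xi\int_u^{u+\xi}\log\Theta' .\tag{4.2}$$
We also have $\pi-\Delta_\xi(u)=\Delta_{\pi-\xi}(u+\xi)$. So, for $\xi$ in a compact subset of $(0,\pi)$, the values of $\Delta_\xi$ lie in a compact subset of $(0,\pi)$. Since $\Theta$ is continuous a.e., it follows that $s$ is positive and continuous on $(0,\pi)$, with $s(\pi-\xi)=s(\xi)$.

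As $\delta\to0^+$, the functions $\Delta_\delta$ decrease to $0$. Thus $\langle\log(\sin\Delta_\delta/\Delta_\delta)\rangle\to0$ by dominated convergence. Averaging (4.2) over $u$, we obtain
$$\liminf_{\delta\to0^+}\frac{s(\delta)}{\sin\delta}\ge J_\Theta .\tag{4.3}$$

Now let $0<\delta<\xi<\pi-\delta$. Apply (3.3) to the values of $\Theta$ at $u$, $u+\delta$, $u+\xi$, and $u+\xi+\delta$, and let $X(u)=S_{12}S_{34}/(S_{13}S_{24})$, which lies in $(0,1)$. Since the mean value is rotation invariant,
$$e^{\langle\log X\rangle}=\frac{s(\delta)^2}{s(\xi)^2},\qquad e^{\langle\log(1-X)\rangle}=\frac{s(\xi+\delta)s(\xi-\delta)}{s(\xi)^2}.$$
By Jensen's inequality, these numbers are at most $\langle X\rangle$ and $1-\langle X\rangle$, respectively. Hence
$$s(\xi)^2\ge s(\delta)^2+s(\xi+\delta)\,s(\xi-\delta),\tag{4.4}$$
with equality only if $X$ is constant a.e.

Take $\delta=\pi/N$ and put $\lambda_j=s(j\delta)/\sin(j\delta)$ for $1\le j\le N-1$. Note that $\lambda_{N-1}=\lambda_1$. Suppose that the smallest of these numbers is $\lambda_j$ with $2\le j\le N-2$. Then (4.4) and the identity $\sin(\xi+\delta)\sin(\xi-\delta)=\sin^2\xi-\sin^2\delta$ give
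$$\lambda_j^2\sin^2(j\delta)\ge\lambda_1^2\sin^2\delta+\lambda_j^2\big(\sin^2(j\delta)-\sin^2\delta\big),$$
that is, $\lambda_j\ge\lambda_1$. Consequently, $\lambda_j\ge\lambda_1$ for every $j$. Letting $N\to\infty$ and $j\pi/N\to\xi$, inequality (4.1) follows from (4.3) and the continuity of $s$.

If $\Theta$ is projective, then equality holds in (4.1) by (3.1). Conversely, suppose that equality holds for a.e. $\xi$, and hence for all $\xi$. Then there is equality in (4.4), so $X=\sin^2\delta/\sin^2\xi$ a.e. By right-continuity, this holds everywhere.

Choose $\delta=\pi/2^l$ with $l\ge2$, and $\xi=2\delta$. Then any four consecutive points of $\delta\mathbb Z$ have the same cross ratio in $\mathbb T$ as their images under $\Theta$. Three distinct points and a cross ratio determine the fourth point. So $\Theta$ agrees modulo $\pi$ on $\delta\mathbb Z$ with a projective transformation of $\mathbb T$. This transformation does not depend on $l$, since it is determined by its values on $\frac\pi4\mathbb Z$, and it preserves orientation.

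By right-continuity, $\Theta$ therefore agrees modulo $\pi$ with a projective lift on all of $\mathbb R$. Both lifts have increments in $(0,\pi)$ over intervals shorter than $\pi$, so their difference is a constant multiple of $\pi$. Thus $\Theta$ is projective. ∎

The next lemma is needed for the equality conditions in Theorem 2.

**Lemma 4.2.** *Let $g\ge0$ be a Borel function on $\mathbb R\times\mathbb R^d$ which is not $0$ a.e. Suppose that, for a.e. $(x,v)$, the function $t\mapsto g(t,x+tv)$ is a.e. equal either to $0$ or to the reciprocal of a positive quadratic polynomial. Then $1/g$ agrees a.e. with a polynomial of degree at most two.*

*Proof.* The map which sends $(x,v,t,\tau)$, $\tau\ne0$, to the pair
$$P=(t,x+tv),\qquad\zeta=\tau(1,v)$$
is a diffeomorphism onto a set of full measure in $\mathbb R^{d+1}\times\mathbb R^{d+1}$. Hence, for a.e. $(P,\zeta)$, we have $g(P)>0$ if and only if $g(P+\zeta)>0$. It follows that $0<g<\infty$ a.e. In the same way, $H=1/g$ satisfies
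$$H(P)=3H(P+\zeta)-3H(P+2\zeta)+H(P+3\zeta)\qquad\text{for a.e. }(P,\zeta).\tag{4.5}$$

Given $R>0$, choose $K$ such that $\{|P|\le R+3:\ H(P)>K\}$ has less than one third of the volume of the unit ball. For a.e. $P$ with $|P|\le R$, there is then a $\zeta$ in the unit ball such that (4.5) holds and the three values of $H$ on its right side are at most $K$. So $H$ is locally essentially bounded.

The mollifications of $H$ satisfy (4.5) for all $(P,\zeta)$, so their third derivatives vanish. They converge to $H$ in $L^1_{\mathrm{loc}}$, which proves the claim. ∎

## 5. Proof of the main results

We prove our theorems in reverse order.

*Proof of Theorem 3.* By monotone convergence and homogeneity, we may assume that $\langle\phi\rangle=1$. We may also assume that the left side of (2.3) is finite. If $\alpha=0$, all statements below about $\Psi$ are to be omitted.

We first change variables so that $\phi$ becomes constant. Put
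$$U(\theta)=\int_0^\theta\phi,\qquad\Theta(u)=\max\{\theta:\ U(\theta)\le u\},\qquad\Psi=V\circ\Theta .$$
Then $\Theta$ and $\Psi$ are lifts, $U(\Theta(u))=u$, and $\Theta$ maps the measure $du$ on $\mathbb T$ to $\phi\,d\theta$. In particular, for a.e. $u$, the functions $U$ and $V$ are differentiable at $\Theta(u)$, with the positive derivatives $\phi(\Theta(u))$ and $w(\Theta(u))$. By the chain rule,
$$\Theta'=\frac1{\phi\circ\Theta}>0,\qquad\Psi'=\frac{w\circ\Theta}{\phi\circ\Theta}>0\qquad\text{a.e.}$$
So both lifts are strictly increasing. With $F=(\Theta')^{-\beta/2}(\Psi')^{-\alpha/2}$, the left side of (2.3) equals
$$\big\langle\!\big\langle F(u)F(\tilde u)\,|\sin(\Theta(\tilde u)-\Theta(u))|^\beta\,|\sin(\Psi(\tilde u)-\Psi(u))|^\alpha\big\rangle\!\big\rangle .\tag{5.1}$$

Next we check that Lemma 4.1 applies. Let $I$ be an interval of length $\pi/4$. The two sine factors in (5.1) are bounded away from $0$ on $I\times(I+\frac\pi2)$. Since (5.1) is finite and $F>0$ a.e., it follows that $F$ is integrable on $I$, and hence on $\mathbb T$. Now
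$$\log\Theta'\le\Theta',\qquad\log\Psi'\le\Psi',\qquad\beta\log\Theta'+\alpha\log\Psi'=-2\log F\ge-2F .$$
Therefore $\log\Theta'$ and $\log\Psi'$ are integrable.

Substituting $\tilde u=u+\xi$, we write (5.1) as $\frac1\pi\int_0^\pi E(\xi)\,d\xi$, where $E(\xi)$ is the mean value of the integrand over $u$. Jensen's inequality, the rotation invariance of the mean value, and Lemma 4.1 yield
$$E(\xi)\ge\left(\frac{s_\Theta(\xi)}{J_\Theta}\right)^{\beta}\left(\frac{s_\Psi(\xi)}{J_\Psi}\right)^{\alpha}\ge\sin^m\xi .$$
Integration over $\xi$ proves (2.3).

If equality holds, then $\Theta$ and $\Psi$ are projective by Lemma 4.1. Hence so are $U=\Theta^{-1}$ and $V=\Psi\circ U$, and $\phi$ and $w$ are elliptic. Conversely, if $\phi$ and $w$ are elliptic, then $\Theta$ and $\Psi$ are projective. By (3.1), the integrand in (5.1) is then $|\sin(\tilde u-u)|^m$, and equality holds. ∎

We now apply Theorem 3 on each trajectory.

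*Proof of Theorem 2.* By Fubini's theorem, changing $g$ on a null set changes $\rho^*g$ only on a null set. So we may assume, in the notation of Section 3, that $g$ is Borel, that $A$ is finite, and that $h(\theta,\cdot)$ vanishes identically whenever $A(\theta)=0$. We normalize $g$ such that
$$w=A^{2/(m+2-d)}$$
has mean value $1$. By (3.4) and (3.5), the inequality to be proved is
$$\kappa_m\int_{\mathbb R^{2d}}\langle\phi_Z\rangle^{m+2}\,dZ\le\kappa_{m-d}.\tag{5.2}$$

Suppose first that $m\ge d$. For every $Z$, apply Theorem 3 to $\phi_Z$ and $w$ with $\beta=d$ and $\alpha=m-d$, and then integrate over $Z$. Since $1+\frac m2=p'$, we can use (3.6), and the factor $|\sin(\theta-\eta)|^d$ cancels. Moreover, $A\,w^{-\alpha/2}=w$ wherever $w>0$. We obtain
$$\kappa_m\int_{\mathbb R^{2d}}\langle\phi_Z\rangle^{m+2}\,dZ\le\big\langle\!\big\langle w(\theta)w(\eta)\,|\sin(V(\theta)-V(\eta))|^{m-d}\big\rangle\!\big\rangle=\kappa_{m-d}.$$
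The last step holds because $V$ maps the measure $w\,d\theta$ on $\mathbb T$ to $d\theta$.

Suppose next that $d-1<m<d$. Apply Theorem 3 to $\phi_Z$ with $\alpha=0$, $\beta=m$, and the constant weight $1$. By (3.6) and Theorem 3.1 with $\lambda=d-m$,
$$\kappa_m\int_{\mathbb R^{2d}}\langle\phi_Z\rangle^{m+2}\,dZ\le\big\langle\!\big\langle A(\theta)A(\eta)\,|\sin(\theta-\eta)|^{m-d}\big\rangle\!\big\rangle\le\kappa_{m-d}.$$
This proves (5.2) in all cases.

We turn to the equality conditions. Let $g$ be given by (2.2), for the moment with $Q$ only positive semidefinite. Since $p'-\frac d2=p'/q'$, scaling in $x$ gives
$$\|g(t,\cdot)\|_{p'}^{q'}=\frac{c}{Q(1,t)}\tag{5.3}$$
for some $c>0$. If $Q$ is positive definite, then (5.3) shows that $w$ is elliptic. With $Z_0=(x_0,v_0)$, every function
$$\phi_Z(\theta)=\big(Q(e_\theta)+|B(Z-Z_0)e_\theta|^2\big)^{-1}$$
is elliptic as well. Hence all inequalities used above are equalities.

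Conversely, suppose that equality holds in (5.2). Then, for a.e. $Z$, the mean value $\langle\phi_Z\rangle$ is finite and equality holds in (2.3). Thus $\phi_Z$ vanishes a.e. or is elliptic. In the latter case, $t\mapsto g(t,x+tv)$ is a.e. the reciprocal of a positive quadratic polynomial. By Lemma 4.2, $g=1/H$ a.e. for a non-negative polynomial $H$ of degree at most two.

The quadratic part of $H$ in the variable $x$ is positive definite. Otherwise $H(t,\cdot)$ would be constant along some direction, and $g(t,\cdot)$ would not belong to $L^{p'}$. Completing the square, we find that $g$ has the form (2.2) with $Q$ positive semidefinite. Since $g$ has finite norm, (5.3) and the remark after (3.2) show that $Q$ is positive definite. ∎

*Proof of Theorem 1.* For non-negative $f$ and $g$, Fubini's theorem, Hölder's inequality, and Theorem 2 give
$$\int_{\mathbb R^{1+d}}g\,\rho f=\int_{\mathbb R^{2d}}f\,\rho^*g\le\|f\|_a\|\rho^*g\|_{a'}\le C_{d,p}\|f\|_a\|g\|_{L^{q'}_tL^{p'}_x}.\tag{5.4}$$
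Since $1<p,q<\infty$, the desired inequality follows by duality.

Suppose that equality holds in Theorem 1 for some $f$ which is not $0$ a.e. Put $g=(\rho f)^{p-1}\|\rho f(t,\cdot)\|_p^{q-p}$, with the value $0$ where $\rho f$ vanishes. Then equality holds throughout (5.4). Hence $g$ is of the form (2.2), and $f$ is a multiple of $(\rho^*g)^{a'-1}$. Conversely, if $g$ is of the form (2.2) and $f=(\rho^*g)^{a'-1}$, then equality holds throughout (5.4), and so also in Theorem 1.

It remains to identify these functions. Let $Y=B(Z-Z_0)$, and let $M\in\mathrm{GL}(2)$ be such that $Q$ has the matrix $(MM^{\mathrm T})^{-1}$. Every $M\in\mathrm{GL}(2)$ arises in this way. By (3.2),
$$\rho^*g(Z)=\pi\det(Q+Y^{\mathrm T}Y)^{-1/2}=\pi\,|\det M|\,\det\big(I+(YM)^{\mathrm T}YM\big)^{-1/2}.$$
Since $a'-1=\frac{p+1}{p-1}$, the proof is complete. ∎

## 6. Applications to oscillators and orthonormal systems

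Our first application is the analogue, for Theorem 1, of the comparison between affine and Euclidean inequalities in [15]. Let $R_\theta f$ be the density of the image of $f\,dZ$ under $Z\mapsto Ze_\theta$. This is the spatial density at time $\theta$ of the solution of
$$\partial_tF+v\cdot\nabla_xF-x\cdot\nabla_vF=0$$
with initial value $f$. The function $\theta\mapsto\|R_\theta f\|_p$ has period $\pi$. For $|\theta|<\pi/2$, we have $R_\theta f(y)=(\cos\theta)^{-d}\rho f(\tan\theta,y/\cos\theta)$, and therefore
$$\pi\big\langle\|R_\theta f\|_p^q\big\rangle=\|\rho f\|^q_{L^q_tL^p_x}.\tag{6.1}$$

**Corollary 6.1.** *Let $\mu$ be a Borel probability measure on $\mathbb T$ and let $0<r<q$. If $f\in L^a(\mathbb R^{2d})$ is non-negative and not $0$ a.e., then*
$$\left\langle\Big(\int_{\mathbb T}\|R_{\theta+\eta}f\|_p^r\,d\mu(\eta)\Big)^{q/r}\right\rangle\le\frac1\pi\,\|\rho f\|^q_{L^q_tL^p_x}\le\frac{C_{d,p}^{\,q}}\pi\,\|f\|_a^q .$$
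*If $\mu$ is not a point mass, then the outer terms are equal if and only if $f$ is one of the extremal functions of Theorem 1 with $M$ a multiple of an orthogonal matrix.*

*Proof.* The first inequality follows from Jensen's inequality for $\mu$, the rotation invariance of $\langle\cdot\rangle$, and (6.1). The second one is Theorem 1.

Let $f$ be an extremal function of Theorem 1. Since $f_p(ZO)=f_p(Z)$ for every $O\in\mathrm O(2)$, the density $R_\theta f$ is a translate of a fixed density dilated by the factor $|M^{-1}e_\theta|$. Thus $\|R_\theta f\|_p=c\,|M^{-1}e_\theta|^{-d/p'}$ for some $c>0$.

By continuity, equality holds in Jensen's inequality if and only if, for every $\theta$, the function $\eta\mapsto|M^{-1}e_{\theta+\eta}|^2$ is constant on the support of $\mu$. Now $|M^{-1}e_\theta|^2$ has the form $c_0+c_1\cos(2\theta-\theta_0)$. If the support of $\mu$ contains two points, the condition is therefore equivalent to $c_1=0$. ∎

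When $\mu$ is Haar measure, Corollary 6.1 gives the sharp $L^r_tL^p_x$ estimate for the oscillator over one period, for every $r<q$.

Our second application concerns the Schrödinger equation. Let $S_{d,p}$ be the smallest constant such that
$$\Big\|\sum_j\nu_j\,|e^{it\Delta}u_j|^2\Big\|_{L^q_tL^p_x}\le S_{d,p}\Big(\sum_j\nu_j^a\Big)^{1/a}\tag{6.2}$$
for all orthonormal systems $(u_j)$ in $L^2(\mathbb R^d)$ and all $\nu_j\ge0$. It is finite in the range (2.1) by [12, 13]. The passage from (6.2) to the kinetic estimate is known (see [19]). We repeat it in order to keep track of the constant.

**Corollary 6.2.** *For all exponents satisfying (2.1),*
$$S_{d,p}\ge(4\pi)^{-1/q}\,C_{d,p}.$$

*Proof.* For $Z=(x,v)$, let $\psi_Z(y)=\pi^{-d/4}e^{-|y-x|^2/2+iv\cdot y}$. Given a continuous $f\ge0$ with compact support, let $\nu_j$ and $u_j$ be the eigenvalues and orthonormal eigenfunctions of the trace class operator
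$$(2\pi)^{-d}\int f(Z)\,|\psi_Z\rangle\langle\psi_Z|\,dZ .$$
Then $\nu_j$ is the integral of $f$ against the probability measure $(2\pi)^{-d}|(\psi_Z,u_j)_{L^2}|^2\,dZ$. The inequalities of Jensen and Bessel give $\sum_j\nu_j^a\le(2\pi)^{-d}\|f\|_a^a$. Moreover,
$$\sum_j\nu_j|e^{it\Delta}u_j|^2=(2\pi)^{-d}\,G_t*\rho f(2t,\cdot),$$
where $G_t=|e^{it\Delta}\psi_0|^2$ is a probability density.

Now replace $f$ by $f(\cdot/\lambda)$ in (6.2) and rescale $x$. The powers of $\lambda$ cancel, because $2/a=1+1/p$, and $G_t$ is replaced by the approximate identity $\lambda^dG_t(\lambda\,\cdot)$. Letting $\lambda\to\infty$ and using Fatou's lemma in $t$, we obtain
$$2^{-1/q}(2\pi)^{-d}\,\|\rho f\|_{L^q_tL^p_x}\le S_{d,p}\,(2\pi)^{-d/a}\|f\|_a .$$
Since $d/a'=1/q$, the claim follows from Theorem 1 and the density of such $f$ in the positive cone of $L^a$. ∎

We do not know whether equality holds in Corollary 6.2. Our proof of Theorem 2 uses a different change of time on each trajectory, and we have not found a substitute for this step when $\phi_Z$ is replaced by an operator valued function.
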